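\documentclass{amsart}

\usepackage{amsmath,amssymb}

\newtheorem*{MainThm}{Main Theorem}
\newtheorem*{RigThm}{Rigidity Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\ind}{\operatorname{ind}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\s}{\mathfrak{s}}
\newcommand{\fa}{\mathfrak{a}}
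\newcommand{\fk}{\mathfrak{k}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fo}{\mathfrak{o}}
\newcommand{\fr}{\mathfrak{r}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\so}{\mathfrak{so}}
\newcommand{\su}{\mathfrak{su}}
\newcommand{\gsl}{\mathfrak{sl}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\tM}{\widetilde{M}}
\newcommand{\tG}{\widetilde{G}}

\begin{document}

\title{On isometric actions of simple Lie groups that are not double
  coset actions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass{57S20, 53C50, 53C24, 37A17}
\keywords{Pseudo-Riemannian manifolds, simple Lie groups, holonomy,
  joinings}

\begin{abstract}
  An isometric action of a non-compact simple Lie group $G$ on a
  finite volume pseudo-Riemannian manifold, with a dense orbit and
  subject to an irreducibility assumption, is expected to be an
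  algebraic action on a double coset space. We show that this is false
  for $\SO_0(n,1)$ and $\SU(n,1)$. These groups have mixing isometric
  actions on compact complete analytic manifolds with full holonomy
  which are not even measurable factors of homogeneous actions. We
  also find where the failure begins. If $G$ is not locally
  $\SL(2,\R)$, the expectation is correct in every dimension when the
  normal bundle to the orbits has index at most two, and in our
  examples this index is three. For $\SU(n,1)$, $n\geq 3$, the examples
  also have the least possible dimension.
\end{abstract}

\maketitle

\section*{Introduction}
\noindent
Let $G$ be a connected non-compact simple Lie group with Lie algebra
$\g$. The basic isometric $G$-actions on finite volume
pseudo-Riemannian manifolds are the left actions on spaces
$K\backslash H/\Gamma$. Here $H$ is a connected Lie group with a
homomorphism $\tG\to H$, the subgroup $\Gamma$ is a lattice, and $K$ is
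a compact subgroup that centralizes the image of $\tG$. We say that a
$G$-manifold is \emph{of double coset type} if it has a smooth
equivariant finite covering by such a space. Since the work of Zimmer
and Gromov \cite{Zimmer,Gromov} it has been expected that there are no
other examples, once reducible constructions are excluded. \'Olafsson
and Quiroga-Barranco \cite{OQ} record this expectation for all
non-compact simple $G$, and study it under the following hypotheses.
\begin{itemize}
\item[(H)] $M$ is a connected, analytic, geodesically complete, weakly
  irreducible pseudo-Riemannian manifold of finite volume, and $G$ acts
  on $M$ analytically and isometrically with a dense orbit.
\end{itemize}
Weak irreducibility means that the restricted holonomy group preserves
no proper non-zero non-degenerate subspace. They confirm the
expectation for $\widetilde{\SO}_0(p,q)$, real rank one included, when
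$\dim M$ is as small as a non-transitive action allows. Results of the
same kind for other groups are in \cite{OQ2,QR,Q20}. A different bound
was used earlier in \cite{Q06}. Write $\ind$ for the largest dimension
of a totally isotropic subspace, and give $\g$ its Killing form. Then a
compact $M$ with a dense orbit is of double coset type if
$\ind M=\ind\g$.

It is known that $\SO_0(n,1)$ and $\SU(n,1)$ have many actions, since
some of their lattices map onto $\Z$ and any diffeomorphism can be
induced; see \cite[\S2.3]{Fisher}. Inducing an isometry of a flat
Lorentz torus gives an isometric action. However, the resulting
manifold is locally the product of an orbit and a torus, so it does not
satisfy (H). Our main result shows that no assumption on the holonomy
can secure the expected conclusion.

\begin{MainThm}
  Let $G$ be $\SO_0(n,1)$ or $\SU(n,1)$, with $n\geq 2$. There is a
  compact connected analytic pseudo-Riemannian manifold $M$, with an
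  analytic isometric $G$-action, such that:
  \begin{enumerate}
  \item $M$ is geodesically complete, and its restricted holonomy group
    is the full group $\SO_0(T_xM)$;
  \item the action is mixing, so that almost every orbit is dense;
  \item for no connected Lie group $H$, discrete subgroup $\Gamma$,
    homomorphism $\tG\to H$ and $\tG$-invariant probability measure
    $m$ on $H/\Gamma$ is $(M,\vol)$ a measurable factor of
    $(H/\Gamma,m)$;
  \item $\dim M=\dim G+2n+5$, the orbits are non-degenerate, and their
    normal bundle has index $3$. If $\g\not\simeq\gsl(2,\R)$, then
    $\ind M=\ind\g+3$.
  \end{enumerate}
  In particular, $M$ satisfies {\rm(H)} and is not of double coset
  type.
\end{MainThm}

Up to local isomorphism, these are all the non-compact simple groups
without Kazhdan's property (T). The next result shows that the examples
appear at the first place where they can.

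\begin{RigThm}
  Let $G$ be a connected non-compact simple Lie group and let $M$
  satisfy {\rm(H)}. Then $M$ is of double coset type in each of the
  following cases.
  \begin{enumerate}
  \item[(a)] $\g\not\simeq\gsl(2,\R)$, the orbits are non-degenerate,
    and their normal bundle has index at most $2$. The conditions on
    the orbits are automatic if $\ind M\leq\ind\g+2$.
  \item[(b)] $\g=\su(n,1)$, $n\geq 3$, and $\dim M\leq\dim G+2n+4$.
  \item[(c)] $\g=\so(n,1)$, $n\geq 10$, and $\dim M\leq\dim G+2n+1$.
  \end{enumerate}
\end{RigThm}

Case (a) has no restriction on the dimension of $M$ or on the real rank
of $G$. By the Main Theorem, the bounds in (a) and (b) are optimal. For
$\so(n,1)$, $n\geq10$, we determine the least dimension of a
counterexample only up to the three values between (c) and the Main
Theorem, which we leave undecided.

Everything depends on the isotropy of the group of isometries of $\tM$
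that centralize the action. In Section~\ref{sec:centralizer} we show,
starting from Gromov's centralizer theorem, that compact isotropy
forces $M$ to be of double coset type. In Section~\ref{sec:isotropy} we
show that, in the three cases above, non-compact isotropy would split
the metric. The examples are built in Section~\ref{sec:construction}. We
enlarge $G$ to a rank one group $S$ in which $G$ has a circle as
centralizer, induce an automorphism of a Heisenberg nilmanifold to $S$,
and identify that circle with the center of the Heisenberg group. This
identification is what makes the holonomy full. In
Section~\ref{sec:proof} we distinguish these actions from homogeneous
ones by their self-joinings, using a theorem of Mozes and Shah
\cite{MS} that rests on Ratner's measure classification. Two auxiliary
facts are proved in the Appendix.

\section{The centralizer of the action and its isotropy}
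\label{sec:centralizer}
\noindent
In this section and the next, $M$ satisfies (H). We lift the action to
a $\tG$-action on $\tM$, and write $g$ for the metric, $X^*$ for the
Killing field defined by $X\in\g$, and $\OO$ for the foliation by
orbits. Let $H$ be the Lie group of all isometries of $\tM$ that commute
with $\tG$, and let $H_0$ be its identity component. The group $H$
contains $\Gamma=\pi_1(M)$ as a discrete subgroup. By completeness, its
Lie algebra $\h$ is identified with the algebra of Killing fields that
commute with all $X^*$.

The next statement is due to Gromov \cite{Gromov}. In this form it is
contained in \cite[\S1, Proposition~1.2 and Lemma~1.8]{OQ}.

\begin{proposition}\label{prop:gromov}
  The action is locally free, and there is a point $x\in\tM$ with the
  following properties.
  \begin{enumerate}
  \item The orbit $\Omega=H_0x$ is open.
  \item There is a homomorphism $\rho$ from $\g$ to the Killing fields
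    of $\tM$ such that $\rho(X)_x=0$ and $[\rho(X),Y^*]=[X,Y]^*$ for all
    $X,Y\in\g$.
  \end{enumerate}
\end{proposition}

We fix such an $x$ and call any $\rho$ as in (2) \emph{admissible}. It
makes $T_x\tM$ an orthogonal $\g$-module with $T_x\OO\simeq\g$ as a
submodule. Let $L$ be the stabilizer of $x$ in $H$, and $\fl$ its Lie
algebra. Isometries and Killing fields that fix $x$ are identified with
their linear parts. Note that $L$ fixes $T_x\OO$ pointwise.

Let $\fk$ be the algebra of Killing fields that vanish at $x$ and
normalize $\{X^*:X\in\g\}$. Derivations of $\g$ are inner, so
$\fk=\fl\rtimes\rho(\g)$. Every subalgebra of $\fk$ complementary to
$\fl$ is the image of an admissible homomorphism. The flows of $\fk$
normalize $H$, and hence preserve $\Omega$.

\begin{lemma}\label{lem:algebraic}
  $L$ is a real algebraic subgroup of $\mathrm{O}(T_x\tM)$. In
  particular, it has finitely many connected components.
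\end{lemma}
\begin{proof}
  Consider the algebraic group of linear isometries of $T_x\tM$ that
  preserve all the covariant derivatives $(\nabla^jR)_x$, $j\geq0$, of
  the curvature, and all the tensors $X^*_x$ and $(\nabla X^*)_x$. It
  contains $L$. Conversely, since $\tM$ is analytic, complete and simply
  connected, each of its elements is the differential of an isometry
  \cite[Ch.~VI, \S\S6--7]{KN}. This isometry preserves every $X^*$,
  because a Killing field is determined by its $1$-jet.
\end{proof}

The main point in the following result is that the open orbit is all of
$\tM$. A statement of this kind for simply connected manifolds of
finite volume is \cite[Theorem~1.7]{BFM}.

\begin{proposition}\label{prop:compact}
  If $L$ is compact, then $M$ is of double coset type.
\end{proposition}
\begin{proof}
  The open set $Hx\simeq H/L$ is $\Gamma$-invariant, and its quotient
  by $\Gamma$ has finite volume. Since $L$ is compact, $\Gamma$ is a
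  lattice in $H$. Therefore $H$ and $H_0$ are unimodular.

  Let $d=\dim M$ and $k=\dim\fl$. For $y\in\tM$, let
  $\Phi_y\in\wedge^d\h^*$ be the pullback of the volume form at $y$ by
  the evaluation map $\h\to T_y\tM$. The map $\Phi$ is continuous and
  $H_0$-equivariant, and $\Phi_y\neq0$ exactly when $H_0y$ is open.
  Unimodularity gives an equivariant identification
  $\wedge^d\h^*\simeq\wedge^k\h$, under which $\Phi_x$ is a generator of
  $\wedge^k\fl$.

  The Killing form of $\h$ is negative definite on $\fl$. Indeed, $L$ is
  compact, and an element of $\fl$ that is central in $\h$ acts
  trivially on $T_x\tM\simeq\h/\fl$ and so vanishes. Hence the invariant
  quadratic form induced on $\wedge^k\h$ is non-zero at $\Phi_x$. It
  takes the same value at $\Phi_y$ for all $y\in\overline\Omega$. So
  every point of $\overline\Omega$ has an open orbit, which shows that
  $\Omega$ is closed. Thus $\Omega=\tM$.

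  We obtain $\tM=H_0/K$, where $K=L\cap H_0$ is compact, and connected
  because $\tM$ is simply connected. Also $H=H_0L$ has finitely many
  components, so the lattice $\Gamma_0=\Gamma\cap H_0$ has finite index
  in $\Gamma$. Since $\tG$ commutes with $H_0$, it acts by right
  translations through a homomorphism to $N_{H_0}(K)/K$. An
  $\Ad(K)$-invariant complement of $\fl$ in its normalizer commutes
  with $\fl$. By Levi's theorem, the homomorphism therefore lifts to the
  centralizer of $K$ in $H_0$. Inversion in $H_0$ now turns
  $\Gamma_0\backslash H_0/K\to M$ into the required covering.
\end{proof}

\section{Structure of the isotropy in low index and low dimension}
\label{sec:isotropy}
\noindent
We now prove the Rigidity Theorem by showing that $L$ is compact. Weak
irreducibility is used in the following way. As $M$ is analytic, its
holonomy algebra is spanned by the values at any one point of the
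tensors $\nabla^jR$ \cite[Ch.~II, \S10 and Ch.~III, \S9]{KN}. So no
proper non-zero non-degenerate distribution is parallel on $\Omega$.

The functions $g(X^*,Y^*)$ are $H$-invariant, hence constant on
$\Omega$ and, by analyticity, on $\tM$. They define a bilinear form on
$\g$, which is invariant because of $\rho$. This form is either zero, or
non-degenerate of index $\ind\g$. If it is zero, then
\[
  \dim M\geq2\dim\g,\qquad \ind M\geq\dim\g\geq2\ind\g.
\]
The first inequality is impossible in cases (b) and (c). The second is
compatible with $\ind M\leq\ind\g+2$ only if $\dim\g\leq4$, that is, if
$\g\simeq\gsl(2,\R)$. So the orbits are non-degenerate in all our cases.
Let $\NN=T\OO^\perp$. The index is superadditive on orthogonal sums, so
$\ind\NN\leq\ind M-\ind\g$. This proves the last claim in (a).

The group $L$ acts faithfully on $\NN_x$, so we may assume that
$\NN\neq0$. Since the $X^*$ are Killing fields and $g(X^*,Y^*)$ is
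constant, we have $\nabla_{X^*}Y^*+\nabla_{Y^*}X^*=0$. Hence
$\nabla_{X^*}Y^*=\frac12[X^*,Y^*]$, and the orbits are totally geodesic.
The skew-symmetric operator $\nabla X^*$ thus preserves $\NN$, and we put
\[
  J_X=\nabla X^*|_{\NN}\in\so(\NN).
\]
These tensors are $H$-invariant, so $\fl$ commutes with every $J_X$ at
$x$. For every admissible $\rho$, the map $J:\g\to\so(\NN_x)$ is a
homomorphism of $\g$-modules. It is non-zero, since otherwise $T\OO$
would be parallel on $\Omega$. In particular, $\NN_x$ is a non-trivial
$\g$-module.

\begin{lemma}\label{lem:splitting}
  Suppose that, for some admissible $\rho$, we have $\NN_x=V\oplus Z$
  with $Z$ a trivial module.
  \begin{enumerate}
  \item If $\g=\so(n,1)$, $n\geq3$, and $V=\R^{n,1}$, then $Z=0$ and
    $\fl=0$.
  \item If $\g=\su(n,1)$, $n\geq2$, and $V=\C^{n,1}$, then $\fl$
    preserves $V$ and $Z$, and acts on $V$ by imaginary scalars.
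    Moreover, either $Z=0$ or $\fl$ annihilates a non-zero vector of $Z$.
  \end{enumerate}
\end{lemma}
\begin{proof}
  The submodules $V$ and $Z$ are non-degenerate and orthogonal. The
  adjoint module does not occur in $V\otimes Z$ or in $\wedge^2Z$, and it
  occurs once in $\so(V)$. So, at $x$, the operator $J_X$ is the action
  of $\beta X$, where $\beta$ is a non-zero scalar, allowed to be complex
  when $\g=\so(3,1)$. It follows that
  \[
    Z=\bigcap_X\ker J_X,\qquad V=\sum_X\operatorname{im}J_X.
  \]
  These formulas extend $V$ and $Z$ to distributions on $\Omega$ that are
  invariant under $H_0$ and under the flows of $\fk$. Also, $\fl$ acts on
  $V$ through the centralizer of $\g$ in $\so(V)$. This centralizer is
  $0$ in case (1) and $i\R$ in case (2).

  Let $E=T\OO\oplus V=Z^\perp$, and consider the tensors
  \[
    A(u,v)=\mathrm{pr}_Z\nabla_uv\quad(u,v\in E),\qquad
    A'(z,z')=\mathrm{pr}_E\nabla_zz'\quad(z,z'\in Z).
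  \]
  They are $H_0$-invariant, and $\fk$-equivariant at $x$. Since $E_x$
  has no trivial submodule, $A'=0$. The tensor $A$ vanishes on
  $T\OO\times T\OO$ because the orbits are totally geodesic. It vanishes
  on mixed pairs because $V\not\simeq\g$. The invariant symmetric forms
  on $V$ are the multiples of $g$, so the symmetric part of $A$ on $V$ is
  $g(u,v)\eta$, for some section $\eta$ of $Z$.

  We claim that $\eta=0$. Let $\theta_X=g(X^*,\cdot)$, and let $z$ be a
  local section of $Z$. Then $\theta_X(z)=0$ and
  $d\theta_X(z,\cdot)=2g(J_Xz,\cdot)=0$. So the flow of $z$ preserves all
  the $\theta_X$ and $d\theta_X$. It therefore preserves $\NN$ and $Z$,
  and it acts on $\NN/Z\simeq V$ preserving the $2$-forms
  $g(J_X\cdot,\cdot)$. On this bundle it is conformal, since
  \[
    (\mathcal L_zg)(u,v)=g(\nabla_uz,v)+g(u,\nabla_vz)
    =-2g(\eta,z)\,g(u,v).
  \]
  Consequently
  \[
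    z\bigl(\tr(J_XJ_Y)\bigr)=4g(\eta,z)\tr(J_XJ_Y).
  \]
  The function $\tr(J_XJ_Y)$ is $H$-invariant, hence constant on
  $\Omega$, and it is non-zero for suitable $X,Y$. This proves the claim.

  Thus $A$ is an invariant $Z$-valued $2$-form on $V$. If $A=0$, then $E$
  and $Z$ are both parallel on $\Omega$, and so $Z=0$. This is what
  happens in case (1), since $\R^{n,1}$ has no invariant $2$-form. In
  case (2) we have $A(u,v)=g(iu,v)\zeta$ for some $\zeta\in Z$, and
  $\zeta\neq0$ unless $Z=0$. As $\fl$ preserves both $A$ and
  $g(i\cdot,\cdot)$, it annihilates $\zeta$.
\end{proof}

The next lemma holds for every $G$, in every dimension and signature,
provided that the orbits are non-degenerate.

\begin{lemma}\label{lem:isotropic}
  If $L$ is not compact, then there is an admissible $\rho$ for which
  $\NN_x$ has a non-zero totally isotropic submodule.
\end{lemma}
\begin{proof}
  Let $\fu$ be the Lie algebra of the unipotent radical of the algebraic
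  group $L$. It is an ideal of $\fk$. Suppose that $\fu\neq0$, and let
  $F\subset\NN_x$ be the subspace annihilated by $\fu$. Then
  $F^\perp=\fu\NN_x$ is non-zero and $\fu$-invariant, so by Engel's
  theorem it meets $F$. The subspace $F\cap F^\perp$ is as required, for
  any $\rho$.

  Suppose that $\fu=0$, so that $L$ is reductive. A connected group that
  normalizes an algebraic torus centralizes it. Hence $\fk$ centralizes
  the center of $\fl$, and it acts on $[\fl,\fl]$ by inner derivations.
  The centralizer of $\fl$ in $\fk$ therefore maps onto
  $\fk/\fl\simeq\g$. By Levi's theorem it contains the image of an
  admissible $\rho$. Since $L$ is not compact, $\fl$ contains a non-zero
  element that is diagonalizable over $\R$. The sum of its eigenspaces in
  $\NN_x$ with positive eigenvalues is a non-zero totally isotropic
  submodule.
\end{proof}

\begin{proof}[Proof of the Rigidity Theorem]
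  By Proposition~\ref{prop:compact} it is enough to show that $L$ is
  compact.

  In case (a), suppose that it is not, and choose $\rho$ by
  Lemma~\ref{lem:isotropic}. The isotropic submodule has dimension at
  most $2$, so it is trivial because $\g\not\simeq\gsl(2,\R)$. Write
  $\NN_x=V\oplus Z$, where $Z$ is the space of invariant vectors and
  $V=Z^\perp\neq0$. Then $\ind Z\geq1$, and so $\ind V\leq1$.

  An irreducible submodule of $V$ is non-trivial, so it cannot be totally
  isotropic. It is therefore non-degenerate, and it is indefinite because
  $\g$ is non-compact. Hence $V$ is irreducible and, up to sign,
  Lorentzian. The only subalgebra of $\so(n,1)$ that is irreducible on
  $\R^{n,1}$ is $\so(n,1)$ itself \cite{DO}. So $\g=\so(n,1)$ with
  $n\geq3$, and $V=\R^{n,1}$. Now Lemma~\ref{lem:splitting}(1) gives
  $Z=0$, a contradiction.

  In case (b), Lemma~\ref{lem:modules} gives $\NN_x=\C^{n,1}\oplus Z$,
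  with $Z$ trivial and $\dim Z\leq2$. A non-zero element of $\so(Z)$ is
  then invertible, so $\fl$ acts trivially on $Z$ by
  Lemma~\ref{lem:splitting}(2). Hence the identity component of $L$ is
  trivial or is the circle of unit scalars on $\C^{n,1}$, and $L$ is
  compact by Lemma~\ref{lem:algebraic}.

  In case (c), Lemmas~\ref{lem:modules} and \ref{lem:splitting}(1) give
  $\fl=0$, so $L$ is finite.
\end{proof}

\section{Twisted suspensions and their holonomy}
\label{sec:construction}
\noindent
From now on, the pair $(G,S)$ is
\[
  \bigl(\SO_0(n,1),\SO_0(n+2,1)\bigr)\quad\text{or}\quad
  \bigl(\SU(n,1),\SU(n+1,1)\bigr).
\]
In both cases $\dim S=\dim G+2n+3$, and $G$ is centralized by a circle
$T=\{\exp(te)\}\subset S$. We normalize $e$ so that $t\mapsto\exp(te)$
has kernel $\Z$. Let $\langle\cdot,\cdot\rangle$ be the Killing form on
the Lie algebra $\s$ of $S$. Put $\kappa=\langle e,e\rangle<0$ and
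$\s'=e^\perp$.

\subsection{The homogeneous model}
Let $E$ be a real vector space of dimension $k\geq1$, and let
$F=E\oplus E^*$. On $F$ consider the symmetric form
\[
  \langle u+u^*,v+v^*\rangle=u^*(v)+v^*(u),
\]
the operator $D$ equal to $1$ on $E$ and to $-1$ on $E^*$, and the
symplectic form $\sigma(f,f')=\langle Df,f'\rangle$. The split
oscillator algebra (see \cite{MR}) is $\fo=\R D\oplus F\oplus\R c$, where
$c$ is central and
\[
  [D,f]=Df,\qquad [f,f']=\sigma(f,f')\,c.
\]
We extend the form to $\fo$ by making $D$ and $c$ isotropic and
orthogonal to $F$, with $\langle D,c\rangle=1$. The result is
non-degenerate and $\ad$-invariant.

Let $N=F\times\R/\Z$ be the Heisenberg group with product
\[
  (f,t)(f',t')=\bigl(f+f',\,t+t'+\tfrac12\sigma(f,f')\bigr).
\]
Its center is the circle $C=\{\exp(tc)\}$. The group
$O=N\rtimes\exp(\R D)$ has Lie algebra $\fo$. The orthogonal sum of our
two forms defines a bi-invariant metric on $S\times O$. Set
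\[
  T'=\{(\exp(te),\exp(-tc))\},\qquad P=\exp(\R D)\times T',
\]
\[
  \mathcal X=(S\times O)/P\simeq(S\times N)/T'.
\]
The Lie algebra $\fr$ of $P$ is spanned by $D$ and $e-c$. It is
non-degenerate, and its orthogonal complement is
\[
  \fm=\s'\oplus\R\xi\oplus F,\qquad \xi=e+\kappa D.
\]
The bi-invariant metric thus descends to a naturally reductive metric on
$\mathcal X$. Its geodesics are orbits of one-parameter subgroups, so it
is complete \cite[Ch.~11]{ONeill}. Since
$\langle\xi,\xi\rangle=\kappa$, sending $e$ to $\xi$ identifies
\begin{equation}\label{eq:m}
  \fm\simeq\s\oplus F
\end{equation}
isometrically. Note that $e\equiv c\equiv\xi$ modulo $\fr$.

Three groups act isometrically on $\mathcal X$. The group $S\times N$
acts on the left. The group $\GL(E)$ acts through the automorphisms of
$O$ that it induces, which preserve the metric and fix $D$ and $c$.
Finally, $G$ centralizes $P$, so it acts by right translations on the
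factor $S$. This last action commutes with the other two.

\begin{proposition}\label{prop:holonomy}
  The holonomy algebra of $\mathcal X$ is $\so(\fm)$.
\end{proposition}
\begin{proof}
  Define a linear map $Y\mapsto A_Y$ from $\s\oplus\fo$ to $\so(\fm)$ by
  $A_Y=\frac12[Y,\cdot]_{\fm}$ for $Y\in\fm$, and $A_Y=\ad Y|_{\fm}$ for
  $Y\in\fr$. The holonomy algebra is the smallest subspace that contains
  the curvature operators $[A_Y,A_{Y'}]-A_{[Y,Y']}$ and is stable under
  brackets with all the $A_Y$ \cite[Ch.~X, \S\S3--4]{KN}. So it is an
  ideal of the Lie algebra $\fa$ generated by the $A_Y$.

  We show that $\fa=\so(\fm)$. Write
  $(u\wedge v)(w)=\langle u,w\rangle v-\langle v,w\rangle u$. For
  $f,f'\in F$ we have $[f,f']_{\fm}=\langle Df,f'\rangle\xi$ and
  $[f,\xi]=-\kappa Df$, while $[f,\s']=0$. Hence
  \[
    A_f=\tfrac12\,Df\wedge\xi.
  \]
  For $Y\in\s'$, the operator $A_Y$ vanishes on $F$, and under
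  \eqref{eq:m} it acts on $\s$ as $\frac12\ad Y$. Therefore
  $[A_Y,f\wedge v]=\frac12f\wedge[Y,v]$ for $v\in\s$. It follows that
  \[
    \{v\in\s:\ f\wedge v\in\fa\ \text{ for all }f\in F\}
  \]
  contains $e$ and is stable under $\ad(\s')$. The hyperplane $\s'$
  generates $\s$, since otherwise it would be a subalgebra normalized by
  $e$, hence an ideal. So the displayed space is a non-zero ideal of
  $\s$, and it equals $\s$. Thus $\fa$ contains $F\wedge\s$, which
  generates $\so(F\oplus\s)$.

  Since $\so(\fm)$ is simple, the holonomy algebra is $\so(\fm)$ or $0$.
  In the second case $Y\mapsto A_Y$ would be a homomorphism onto
  $\so(\fm)$. The image of $\fo$ would then be a non-zero solvable ideal,
  which is absurd.
\end{proof}

\subsection{Compact quotients}
Suppose that we are given:
\begin{itemize}
\item a torsion-free cocompact lattice $\Lambda\subset S$,
\item a homomorphism $\varrho:\Lambda\to\GL(E)$, and
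\item a $\varrho(\Lambda)$-invariant lattice $\Delta\subset F$ with
  $\sigma(\Delta,\Delta)\subset2\Z$.
\end{itemize}
Then $\Delta\times\{0\}$ is a subgroup of $N$, and the nilmanifold
$\mathcal Y=\Delta\backslash N$ is a principal $C$-bundle over the torus
$\T=F/\Delta$. The group $\Lambda\ltimes\Delta$ acts on $S\times N$ by
\[
  (\lambda,\delta)(s,y)=\bigl(\lambda s,\ \delta\cdot\varrho(\lambda)y\bigr).
\]
It also acts on $\mathcal X$, by isometries that commute with $G$. The
quotient of $S\times N$ is the compact manifold
$\widehat M=\Lambda\backslash(S\times\mathcal Y)$. The circle $T'$ acts
freely on $\widehat M$, because $T$ acts freely on $\Lambda\backslash S$.
Hence
\[
  M=(\Lambda\ltimes\Delta)\backslash\mathcal X=\widehat M/T'
\]
is a compact connected analytic pseudo-Riemannian manifold with an
analytic isometric $G$-action. It is complete and has full restricted
holonomy. Its volume is induced by the Haar measure of $S\times N$, and
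we normalize it to be a probability measure. Dividing by $C$ gives an
equivariant map
\[
  M\longrightarrow\overline M=\Lambda\backslash(S/T\times\T).
\]

\begin{proposition}\label{prop:mixing}
  If $\varrho(\Lambda)$ is ergodic on $\T$, then the $G$-action on $M$ is
  mixing.
\end{proposition}
\begin{proof}
  A $G$-invariant function in $L^2(M)$ lifts to a function on
  $\widehat M$ that is invariant under $G$ and $T'$. The whole group $S$
  acts on $\widehat M$ by right translations on the first factor,
  preserving the measure. By the Howe--Moore theorem \cite{HM} the
  function is $S$-invariant. Being invariant under both $T$ and $T'$, it
  is also $C$-invariant. So it comes from a $\varrho(\Lambda)$-invariant
  function on $\T$, and it is constant. Thus $G$ is ergodic, and it is
  mixing by the Howe--Moore theorem for $G$.
\end{proof}

\begin{remark}
  The construction has a great deal of freedom. Some cocompact lattices
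  in $\SO_0(n+2,1)$ map onto non-abelian free groups \cite{Lubotzky}, and
  their finite index subgroups map onto every finitely generated group.
  So for $G=\SO_0(n,1)$ any finitely generated subgroup
  $\Theta\subset\GL(k,\Z)$ occurs as $\varrho(\Lambda)$, with
  $\Delta=2\Z^k\oplus\Z^k$. Whenever $\Theta$ is ergodic on $\T$, the
  manifold $M$ satisfies (H). A classification under (H) for this $G$
  would have to accommodate all of these toral actions.
\end{remark}

\section{Proof of the Main Theorem}
\label{sec:proof}
\noindent
By results of Millson \cite{Millson} and Kazhdan \cite{Kazhdan}, the
group $S$ has a torsion-free cocompact lattice $\Lambda$ with a
surjective homomorphism $\chi:\Lambda\to\Z$. Let
$\alpha=\left(\begin{smallmatrix}2&1\\1&1\end{smallmatrix}\right)$, with
eigenvalues $\tau^{\pm1}$. Take $k=1$. Identify $\R^2$ with $F$ so that
$E$ and $E^*$ are the eigenlines for $\tau$ and $\tau^{-1}$, and so that
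$\Delta=\Z^2$ satisfies $\sigma(\Delta,\Delta)=2\Z$. Put
$\varrho(\lambda)=\tau^{\chi(\lambda)}$. Then $\Lambda$ acts on $\T$
through the powers of $\alpha$. Let $M$ be the manifold of
Section~\ref{sec:construction} for these data.

Claims (1) and (2) follow from Propositions~\ref{prop:holonomy} and
\ref{prop:mixing}, since $\alpha$ is ergodic.

\subsection{Dimension and index}
By \eqref{eq:m} we have $\dim M=\dim S+2=\dim G+2n+5$. The tangent space
to an orbit is $\g\subset\s$, which is non-degenerate. The Killing form
of $\s$ has two positive directions on the orthogonal complement of $\g$,
and $F$ adds one more. So the normal space, of dimension $2n+5$, has
index $3$. The signature of $M$ is
\[
  \Bigl(n+3,\ \tbinom{n+2}{2}+1\Bigr)\quad\text{or}\quad
  \bigl(2n+3,\ (n+1)^2+1\bigr),
\]
in the orthogonal and the unitary case respectively. Finally,
$\ind\so(n,1)=n$ for $n\geq3$, and $\ind\su(n,1)=2n$ for $n\geq2$. This
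proves (4).

\subsection{Self-joinings}
A self-joining of a probability preserving action on $(W,\nu)$ is an
invariant measure on $W\times W$, for the diagonal action, whose two
marginals are $\nu$. The self-joinings form a compact space under
convergence on measurable rectangles. When $W$ is a manifold, this is the
same as weak convergence. Say that an ergodic action has \emph{closed
  joinings} if its ergodic self-joinings form a closed subset.

\begin{lemma}\label{lem:factors}
  If an ergodic action has closed joinings, then so does each of its
  measurable factors.
\end{lemma}
\begin{proof}
  The factor map induces a continuous map on self-joinings, which
  preserves ergodicity. Every ergodic self-joining $\lambda$ of the factor
  is the image of an ergodic self-joining. Indeed, take the relatively
  independent extension of $\lambda$. Almost every one of its ergodic
  components has the right marginals and has image $\lambda$, because
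  these measures are ergodic. So the ergodic self-joinings of the factor
  form the continuous image of a compact set.
\end{proof}

\begin{lemma}\label{lem:notclosed}
  The $G$-action on $\overline M$ does not have closed joinings.
\end{lemma}
\begin{proof}
  We first consider $\alpha$, which is measurably isomorphic to a
  Bernoulli shift \cite{Katznelson}. Let $\omega$ and $\omega'$ be
  independent copies of that shift. For $j\geq2$, let $\epsilon$ be a
  stationary Markov chain on $\{0,1\}$, independent of both, that changes
  state with probability $1/j$. Put $\omega''_i=\omega_i$ if
  $\epsilon_i=0$, and $\omega''_i=\omega'_i$ otherwise. Conditionally on
  $\epsilon$, the process $\omega''$ has the law of $\omega$. So the law
  $\lambda_j$ of $(\omega,\omega'')$ is a self-joining of $\alpha$. It is
  ergodic, being a factor of a product of mixing processes. As
  $j\to\infty$, it converges to the average $\lambda_\infty$ of the
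  diagonal joining and the product joining.

  Given a self-joining $\lambda$ of $\alpha$, the product of $\lambda$
  with Haar measure induces a probability measure $\lambda^*$ on
  \[
    \Lambda\backslash(S/T\times\T\times\T)\subset
    \overline M\times\overline M.
  \]
  This is a self-joining of the $G$-action. The map
  $\lambda\mapsto\lambda^*$ is continuous, affine and injective. If
  $\lambda$ is ergodic, then $S$ is ergodic on
  $\Lambda\backslash(S\times\T\times\T)$, and so is $G$ by the Howe--Moore
  theorem. Hence the $\lambda_j^*$ are ergodic. Their limit
  $\lambda_\infty^*$ is the average of two distinct invariant measures, so
  it is not ergodic.
\end{proof}

Suppose now that $(M,\vol)$ is a measurable factor of some
$(H/\Gamma,m)$ as in (3). Since $\vol$ is ergodic, we can replace $m$ by
an ergodic component. By Lemma~\ref{lem:MS}, applied to
$(H\times H)/(\Gamma\times\Gamma)$, the action on $(H/\Gamma,m)$ has
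closed joinings. By Lemma~\ref{lem:factors} the same holds for its factor
$\overline M$. This contradicts Lemma~\ref{lem:notclosed} and proves (3).

Finally, suppose that there is a smooth equivariant finite covering
$K\backslash H/\Gamma\to M$, with $\Gamma$ a lattice. The Haar measure of
$H/\Gamma$ is then sent to an absolutely continuous invariant probability
measure on $M$. By ergodicity this measure is $\vol$, which contradicts
(3). So $M$ is not of double coset type, and the proof of the Main
Theorem is complete. \qed

\appendix
\section{Facts on small modules and on ergodic measures}
\noindent
We first identify the modules that can occur in cases (b) and (c) of the
Rigidity Theorem.

\begin{lemma}\label{lem:modules}
  For $n\geq10$, a non-trivial real $\so(n,1)$-module of dimension at most
  $2n+1$ is the sum of $\R^{n,1}$ and a trivial module. For $n\geq3$, a
  non-trivial real $\su(n,1)$-module of dimension at most $2n+4$ is the
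  sum of $\C^{n,1}$ and a trivial module.
\end{lemma}
\begin{proof}
  We use Weyl's dimension formula. Apart from the trivial and the standard
  ones, the irreducible modules of $\so(n+1,\C)$ have dimension at least
  $\min\bigl(n(n+1)/2,\,2^{\lfloor n/2\rfloor}\bigr)$. This exceeds $2n+1$
  for $n\geq10$.

  Apart from the trivial module, the standard one and its dual, the
  irreducible modules of $\gsl(n+1,\C)$ have dimension at least
  $n(n+1)/2$. This exceeds $2n+4$ for $n\geq5$. For $n=3,4$ the only
  further candidates are $\wedge^2\C^4$, $S^2\C^4$, $\wedge^2\C^5$ and
  their duals. The first is quaternionic for $\su(3,1)$, and the others are
  not self-conjugate. So the corresponding real modules have dimensions
  $12$, $20$ and $20$, which are too large.

  In both families the dimension bound leaves room for only one copy of
  the standard module.
\end{proof}

The second fact is a consequence of the following result of Mozes and
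Shah \cite[Theorem~1.1]{MS}. Let $H$ be a connected Lie group, $\Gamma$ a
discrete subgroup, and $U$ an $\Ad$-unipotent one-parameter subgroup. Let
$\mu_j$ be $U$-ergodic probability measures on $H/\Gamma$ that converge
weakly to a probability measure $\mu$, with stabilizer $H_\mu$. Take
$y\in\supp\mu$, and elements $h_j\to1$ such that $h_jy\in\supp\mu_j$ and
the $U$-trajectory of $h_jy$ is equidistributed for $\mu_j$. (Such $h_j$
exist by Birkhoff's theorem.) Then $\supp\mu=H_\mu y$, and there is $j_0$
such that:
\begin{itemize}
\item $\supp\mu_j\subset h_j\supp\mu$ for $j\geq j_0$, and
\item $\mu$ is invariant and ergodic under the group generated by the
  subgroups $h_j^{-1}Uh_j$, $j\geq j_0$.
\end{itemize}

\begin{lemma}\label{lem:MS}
  Let a connected non-compact simple Lie group $G$ act on $H/\Gamma$
  through a homomorphism $\phi:G\to H$. If a sequence of $G$-ergodic
  probability measures $\mu_j$ converges weakly to a probability measure
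  $\mu$, then $\mu$ is $G$-ergodic.
\end{lemma}
\begin{proof}
  Let $U$ be the image under $\phi$ of the one-parameter subgroup generated
  by a non-zero nilpotent element of $\g$. By the Mautner phenomenon
  \cite{Moore}, each $\mu_j$ is $U$-ergodic, so the result above applies.
  The measure $\mu$ is $G$-invariant, so $\phi(G)\subset H_\mu$. For large
  $j$, the orbit of $y$ under $h_j^{-1}\phi(G)h_j$ lies in $H_\mu y$. Hence
  $\phi_j=\Ad(h_j^{-1})\circ d\phi$ takes values in the Lie algebra
  $\h_\mu$ of $H_\mu$.

  Let $\mathfrak i$ be the ideal of $\h_\mu$ generated by $d\phi(\g)$. The
  homomorphisms $\g\to\h_\mu/\mathfrak i$ induced by the $\phi_j$ tend to
  zero. The neutral element of an $\gsl_2$-triple in $\g$ has a non-zero
  integer eigenvalue in every non-trivial $\g$-module. Applying this to the
  adjoint representation of $\h_\mu/\mathfrak i$, we see that for large $j$
  these homomorphisms have central image. As $\g$ is simple, they vanish.

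  After discarding finitely many terms, all the groups $h_j^{-1}Uh_j$ thus
  lie in the connected subgroup with Lie algebra $\mathfrak i$. This
  subgroup is therefore ergodic for $\mu$. By the Mautner phenomenon again,
  it fixes every $G$-invariant vector of $L^2(\mu)$. So these vectors are
  constant.
\end{proof}

\end{document}
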